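\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{openproblem}{Open Problem}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\out}{out}

\begin{document}
\title{Circuit Depth Reductions via Local Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Golovnev, Kulikov, and Williams showed that a circuit with $s$ binary gates and arbitrary depth is an OR of $2^{s/3.9}$ CNFs of constant width. We lower the exponent to $(1/6+\eps)s$ for every $\eps>0$, with width depending only on~$\eps$. If the function depends on $n$ variables, we also obtain the exponent $(s-n+1)/5+\eps s$. Hence circuits of size $cn$ have depth-three circuits of size $2^{(1-\Omega(1))n}$ and constant bottom fan-in for all $c<6$, where the known range was $c<3.9$. Similarly, a matrix with a linear circuit of size $s$ can be brought to rank $(1/6+\eps)s$, rather than $s/4$, by a constant number of changes per row.

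The proof treats a CNF as a local decoder that recovers the values of all gates from the input and a short advice string. This lets us branch on gates deep inside the circuit, and it removes one gate per input at almost no cost.
\end{abstract}

\section{Introduction}

A circuit of size $s$ is easy to verify once the values of its $s$ gates are given, since each check involves three bits. A depth reduction asks for fewer bits and lets each check read more of the input. If $t$ bits suffice and each check reads $k$ input variables, the function is an OR of $2^t$ $k$-CNFs. We study how small $t$ can be when $k$ is a constant and the depth of the circuit is unrestricted. We first recall what is known about the two models.

\paragraph{Unrestricted Circuits.}
Gate elimination gave explicit lower bounds of $(3+\frac1{86})n-o(n)$~\cite{FGHK16} and $3.1n-o(n)$~\cite{LY22}. Progress in 2026 has been rapid. The account in~\cite{CGKK26} lists a bound of $4n-O(\log n)$ by Mishra and Santhanam, a bound of $(4.5624-\eps)n$ by McGuire, Schlesinger, and Williams, and announcements of superlinear bounds. Our question concerns the structure of all small circuits, and we use none of these results.

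\paragraph{Depth-Three Circuits.}
Parity requires an OR of $2^{n/k-1}$ $k$-CNFs~\cite{PPZ97}, so $t$ cannot be much smaller than $s/k$. For unbounded bottom fan-in, the long-standing lower bound $2^{\Omega(\sqrt n)}$ was recently improved~\cite{Ope26,LZ26}.

\subsection{Known Depth Reductions}

Valiant~\cite{Val77} showed that $t=\eps s$ and constant $k$ suffice for series-parallel circuits. He obtained $t=o(n)$ and $k=n^{\eps}$ for circuits of linear size and logarithmic depth. His argument removes wires to shorten all paths, and this cannot be done in general graphs~\cite{Sch83}.

The closest work to ours is by Golovnev, Kulikov, and Williams~\cite{GKW21}. For unrestricted circuits they obtained $t=\lceil s/3.9\rceil$ with $k=16$. For linear circuits they obtained rank $s/4$ after $16$ changes per row. We know of no later improvement of these constants for any constant $k$; the first is still the one quoted in~\cite{GG26}. They also asked whether, for every $c$, circuits of size $cn$ are ORs of $2^{(1-\delta(c))n}$ CNFs of constant width for some $\delta(c)>0$.

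\subsection{Our Results}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $k$ such that the following holds. Let $f$ be a Boolean function that depends on $n$ variables and has a circuit of size $s$. Then $f$ is an OR of at most
\[
\min\left\{2^{(1/6+\eps)s},\ 2^{(s-n+1)/5+\eps s}\right\}
\]
$k$-CNFs. Each of these CNFs is a conjunction of at most $s+1$ functions of at most $k$ variables.
\end{theorem}

For a matrix $M$ over $\F_2$, let $\R_M(r)$ be the least $k$ such that changing at most $k$ entries in each row of $M$ brings its rank to $r$ or below.

\begin{theorem}\label{thm:linear}
For every $\eps>0$ there is a $k$ such that every matrix $M\in\F_2^{m\times n}$ with a linear circuit of size $s$ satisfies $\R_M(\lfloor(1/6+\eps)s\rfloor)\le k$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
 & \cite{GKW21} & this paper\\
\midrule
number of CNFs & $2^{\lceil s/3.9\rceil}$ & $2^{(1/6+\eps)s}$\\
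sizes $cn$ that give $2^{(1-\Omega(1))n}$ CNFs & $c<3.9$ & $c<6$\\
rank for linear circuits & $s/4$ & $(1/6+\eps)s$\\
width, or changes per row & $16$ & $k(\eps)$\\
\bottomrule
\end{tabular}
\caption{Depth reductions for circuits of unrestricted depth.}
\end{table}

These results have two limitations. The constant $k(\eps)$ is very large, and we claim no improvement at width $16$. Also, we settle the question of~\cite{GKW21} only for $c<6$; we could neither prove nor refute it for all $c$.

\subsection{Motivating Example}

The following informal calculation explains the constants. Consider a tree-like part of a circuit in which all gates are XORs of out-degree two. Learning the value of a gate $g=a\oplus b$ removes $g$ and its two successors. It also removes one of $a,b$, which are now equal up to negation. So one bit removes four gates, as in~\cite{GKW21}.

A successor $h=g\oplus u$ has now been replaced by $u$, and so $u$ has out-degree three. Learning $u$ removes \emph{five} gates and again creates gates of out-degree three. In the long run, one bit removes five gates. The gate $u$ may be far from the inputs, so the reduction of~\cite{GKW21}, which checks every guess immediately, cannot branch on it. We defer all checks to the end.

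Next, a clause can read input variables for free. We may therefore treat the inputs as constants, and each of them removes a gate. This leaves a cost of about $(s-n)/5$ bits. Guessing the whole input costs $n$ bits, and $\min\{n,(s-n)/5\}\le s/6$.

Section~\ref{sec:moves} obtains the rate five for all gate types and in the presence of short cycles. Section~\ref{sec:reductions} performs the simplifications in a constant number of parallel rounds, which keeps the width constant.

Several ingredients come from earlier work. Branching on internal gates, merging the operands of a known XOR gate, and the unbalanced branching on AND gates are from~\cite{GKW21}. Constant propagation and local rewiring are standard in gate elimination (see~\cite{FGHK16,CGKK26}). Local computation from shared bits is Valiant's model~\cite{Val77}, and encodings that skip forced values go back to~\cite{PPZ97}. Local algorithms with advice, and scheduling by colorings, come from distributed computing~\cite{Lin92,BBK24}.

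\section{Definitions and Preliminaries}

\subsection{Circuits and Local Covers}

A circuit $\C$ has input variables and $s$ \emph{gates}, each computing an arbitrary binary Boolean operation. It is \emph{linear} if all gates are XORs. We fix a topological order of the gates, to which the words \emph{earlier} and \emph{later} refer. The value of a gate $g$ on input $x$ is $g(x)$. Logarithms are base two.

The \emph{gate graph} of $\C$ is the undirected multigraph whose vertices are the gates and whose edges are the wires between gates. The \emph{cycle rank} of a multigraph with $V$ vertices, $E$ edges, and $p$ components is $E-V+p$. It does not increase when a vertex is deleted or an edge is contracted. Let $\mu(\C)\le 2s$ be the cycle rank of the gate graph. If this graph is connected and at least $n$ wires leave the inputs, then
\begin{equation}\label{eq:mu}
\mu(\C)\le (2s-n)-s+1=s-n+1 .
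\end{equation}

\begin{definition}
An \emph{$(N,k)$-cover} of $\C$ is a family of at most $N$ tuples $(\hat g)_g$ of Boolean functions, indexed by the gates. Every $\hat g$ must depend on at most $k$ input variables, and for every $x$ some tuple must satisfy $\hat g(x)=g(x)$ for all $g$.
\end{definition}

\subsection{Residual Circuits}

A \emph{residual circuit} consists of a subset of the gates of $\C$, called \emph{live}, and one equation $g=\mathrm{op}(a,b)$ for each live gate $g$. Each operand is a constant or an earlier live gate. Each occurrence of a live gate as an operand is a \emph{wire}, and $\out(g)$ is the number of wires leaving $g$. Distances are measured along wires, ignoring direction. Substituting an input $x$ into $\C$ gives a residual circuit whose equations are satisfied by the values $g(x)$.

A live gate is \emph{proper} if its operands are two distinct live gates and its operation depends on both. A proper gate is \emph{clean} if $\out(g)\ge1$ and \emph{regular} if $\out(g)=2$. Every proper gate is either an \emph{XOR gate}, $g=a\oplus b\oplus e$, or an \emph{AND gate}, $g=(a\oplus e_1)(b\oplus e_2)\oplus e$, where $e,e_1,e_2$ are constants. The \emph{rare} value $e\oplus1$ of an AND gate determines both operands; its other value is \emph{common}. The value $a=e_1$ \emph{blocks} $g$, that is, it determines $g$.

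To \emph{retire} a gate is to remove it and its equation, and to record a \emph{rule} that expresses it through at most two gates that are still live. We use three operations.
\begin{description}
\item[Substitution.] Retire $g$ with a rule saying that it is a constant, or an earlier live gate up to negation. Plug this into the successors of $g$, absorbing negations into their operations.
\item[Postponing.] If $\out(g)=0$, retire $g$ with its equation as the rule.
\item[Rewiring.] If $h$ has operands $a,b$ and $b$ has operands $a,d$, rewrite $h$ as a function of $a,d$. Here $a,b,d$ are live gates.
\end{description}
No operation increases the number of wires. An assignment that satisfies the old equations and the recorded rules also satisfies the new equations.

\subsection{Moves}

\begin{definition}
Let $v$ be a live gate, and let $U$ be the set of gates within distance $\rho$ of $v$. A \emph{$(c,\rho)$-move at $v$} consists of a set $Q\subseteq U$ of \emph{queried} gates, a set $\Omega\subseteq\{0,1\}^Q$ of \emph{outcomes}, and for each $\omega\in\Omega$ a sequence of operations that retires $\gamma(\omega)\ge1$ gates. We require that:
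\begin{enumerate}
\item all gates that are retired, or that occur in a new equation or rule, lie in $U$;
\item every assignment satisfying the equations of the gates in $U$ restricts on $Q$ to some $\omega\in\Omega$, and satisfies the rules recorded for this $\omega$;
\item $\sum_{\omega\in\Omega}2^{-\gamma(\omega)/c}\le1$.
\end{enumerate}
\end{definition}

We call $\gamma(\omega)$ the \emph{gain}. A move remains a move when $c$ is decreased. A $(c,\rho)$-move at a gate at distance $d$ from $v$ is a $(c,\rho+d)$-move at $v$. Moves at gates more than $2\rho$ apart have disjoint sets $U$, so they can be performed simultaneously. For $c=5$ and two outcomes, the third condition holds for each of the pairs of gains
\begin{equation}\label{eq:pairs}
(5,5),\qquad(4,7),\qquad(3,8),
\end{equation}
since $2^{-4/5}+2^{-7/5}<0.96$ and $2^{-3/5}+2^{-8/5}<0.99$.

\section{Local Simplifications}\label{sec:moves}

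In this section we show that a residual circuit of bounded out-degree has many moves with $c$ close to $5$. Whenever a construction leaves a choice, we resolve it by the order of the gates.

A gate that is not clean can be retired without a query. If it is improper, its own equation gives a substitution. If its out-degree is zero, it can be postponed. In both cases we get a $(5,2)$-move with one outcome, which we call a \emph{free move}. In particular, once the value of a gate is known, we can retire it and then all of its successors, since each of them has a constant operand.

\subsection{Propagating Constants}

\begin{lemma}\label{lem:prop}
Let $T$ be a set of at least two gates with known values, and suppose that all gates within distance $7$ of $T$ are clean. Let $e=1$ if a wire joins the two earliest gates of $T$, and let $e=0$ otherwise. Then substitutions retire at least
\[
\min\Big\{8,\ 4-e+\sum_{g\in T}(\out(g)-1)\Big\}
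\]
gates. All of them lie within distance $7$ of $T$, and none precedes the earliest gate of $T$.
\end{lemma}

\begin{proof}
While $|T|<8$ and some gate outside $T$ has both operands in $T$, add that gate to $T$. Its value is known. Since it is clean, adding it does not change the two earliest gates of $T$ and does not decrease the sum. There are at most six additions. If $|T|\ge8$ at the end, retire $T$.

Otherwise, the wires leaving $T$ end in distinct gates, and we retire these gates together with $T$. At most $2(|T|-2)+e$ wires have both ends in $T$. So the number of retired gates is at least
\[
|T|+\sum_{g\in T}\out(g)-2(|T|-2)-e=4-e+\sum_{g\in T}(\out(g)-1).\qedhere
\]
\end{proof}

\subsection{Gates of Large Out-Degree}

\begin{lemma}\label{lem:three}
If $\out(v)\ge3$, then there is a $(5,10)$-move at $v$.
\end{lemma}

\begin{proof}
If some gate within distance $8$ of $v$ is not clean, use its free move. Otherwise the wires leaving $v$ end in distinct gates. Let $a,b$ be the operands of $v$, with $a$ earlier than $b$. We query $v$.
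\begin{description}
\item[Case 1: $\out(v)\ge4$.] Retire $v$ and four successors. The gains are $(5,5)$.
\item[Case 2: $\out(v)=3$ and $v$ is an XOR gate.] Retire $v$ and its successors. The value of $v$ tells us whether $b=a$ or $b=\neg a$, so we also retire $b$. The gains are $(5,5)$.
\item[Case 3: $\out(v)=3$ and $v$ is an AND gate.] If $a$ or $b$ has out-degree one, then retire $v$, postpone that operand, and retire the successors of $v$. The gains are $(5,5)$.

Otherwise $\out(a),\out(b)\ge2$. The common value retires $v$ and its three successors. The rare value determines $T=\{a,b,v\}$, and Lemma~\ref{lem:prop} retires at least $3+1+1+2=7$ gates. The gains are at least $(4,7)$.
\end{description}
Each case is covered by~\eqref{eq:pairs}. The retired gates lie within distance $8$ of $v$, so all new equations and rules involve only gates within distance $10$.
\end{proof}

\subsection{Regular Regions with an AND Gate}

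\begin{lemma}\label{lem:and}
If $v$ is an AND gate and all gates within distance $10$ of $v$ are regular, then there is a $(5,15)$-move at $v$.
\end{lemma}

\begin{proof}
Suppose first that three gates within distance $2$ of $v$ are pairwise adjacent. Call them $p,q,h$ in topological order. Then $h$ has operands $p,q$, and $q$ has operands $p,d$ for a gate $d\notin\{p,q,h\}$. Rewire $h$ to $p,d$. Now $\out(d)=3$, and we apply Lemma~\ref{lem:three} at $d$. The gate $d$ was within distance $3$ of $v$, and the new wire shortens distances by at most one. So the whole move has radius at most $14$ in the old circuit.

Now assume that there is no such triangle. Let $a,b$ be the operands of $v$, with $a$ earlier than $b$, and let $a_1,a_2$ be the operands of $a$. No wire joins $a$ to $b$, or $a_1$ to $a_2$. Querying a regular gate always retires at least three gates, namely the gate and its successors.
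\begin{description}
\item[Case 1: $a$ is an XOR gate.] Query $v$. Its rare value determines $T=\{a,b,v\}$. Lemma~\ref{lem:prop} retires at least $7$ gates, none of which precedes $a$. Since $a$ is known, we can also replace the later of $a_1,a_2$ by the earlier one, up to negation. The gains are at least $(3,8)$.
\item[Case 2: $a$ is an AND gate whose rare value blocks $v$.] Query $a$. Its rare value determines $T=\{a_1,a_2,a,v\}$, and Lemma~\ref{lem:prop} retires at least $8$ gates. The gains are at least $(3,8)$.
\item[Case 3: $a$ is an AND gate whose common value blocks $v$.] Query $a$. Its common value determines $\{a,v\}$, and its rare value determines $\{a_1,a_2,a\}$. By Lemma~\ref{lem:prop}, the gains are at least $(5,7)$.
\end{description}
Again~\eqref{eq:pairs} applies, and all gates involved lie within distance $11$ of $v$.
\end{proof}

\subsection{Regular Regions of XOR Gates}

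This is the setting of the motivating example. A short cycle can reduce the number of retired gates. The dimension count below shows that it then also reduces the number of outcomes.

\begin{lemma}\label{lem:xor}
Let $L\ge1$ be an integer. If all gates within distance $10L$ of $v$ are regular XOR gates, then there is a $(5-1/L,\,10L+2)$-move at $v$.
\end{lemma}

\begin{proof}
The equation of a gate in this region is linear and involves a \emph{triple} of gates. These equations have linearly independent linear parts, because their latest gates are distinct.

Start with $T=\{v\}$, and call $v$ a \emph{seed}. While $|T|<5L$, take the first of the following actions that applies.
\begin{enumerate}
\item If some triple has exactly two gates in $T$, add its third gate.
\item If there are fewer than $L$ seeds, add an operand of the earliest gate of $T$ as a new seed.
\item Stop.
\end{enumerate}
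The set $T$ stays within distance $10L-2$ of $v$. Hence each gate of $T$ lies in exactly three triples: its own and those of its two successors.

Let $N$ be the set of equations whose triples meet $T$, and let $W$ be the set of gates occurring in them. The solutions of $N$ form an affine subspace of $\F_2^W$ of codimension $|N|$. We query $Q=T$ and let $\Omega$ be the projection of this subspace to $T$. Let $r=\dim\Omega$. The seeds determine all of $T$, so $r\le L$.

Fix $\omega\in\Omega$. The solutions extending $\omega$ form an affine subspace of codimension $|N|+r$. After the values on $T$ are plugged in, each equation of $N$ has at most two variables. Therefore $W$ splits into gates that are constant on this subspace and classes of gates that are equal up to negation, and the number of classes is the dimension of the subspace. Keep the earliest gate of each class, and retire all other gates of $W$ by substitution. The gain is $\gamma=|N|+r\ge1$ for each of the $2^r$ outcomes. It remains to show that $\gamma\ge(5-1/L)r$.

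If $|T|=5L$, then $\gamma\ge|N|\ge|T|\ge5r$. Otherwise the process stopped by the third action. There are then $L$ seeds, and each seed other than $v$ was immediately followed by an action of the first kind. Hence $|T|\ge2L-1$. Moreover, every triple of $N$ has one or three gates in $T$. Suppose that $i$ of them have three. These give $i$ independent equations on $T$, so $r\le|T|-i$. Counting incidences gives $3|T|=3i+(|N|-i)$. Thus
\[
\gamma=|T|+2(|T|-i)+r\ \ge\ 2L-1+3r\ \ge\ (5-1/L)\,r ,
\]
where the last step uses $r\le L$.
\end{proof}

\subsection{Many Disjoint Moves}

From now on $L\ge3$ is an integer, and
\[
c=5-1/L,\qquad \rho=10L+15,\qquad \beta=(L+2)^{2\rho+1},\qquad K=(L+2)\beta^2 .
\]
Call a live gate $v$ a \emph{center} if
\begin{enumerate}
\item[(i)] $v$ is not clean, or $\out(v)\ge3$; or
\item[(ii)] all gates within distance $\rho$ of $v$ are regular.
\end{enumerate}
Every center has a $(c,\rho)$-move. In case (i), use a free move or Lemma~\ref{lem:three}. In case (ii), use Lemma~\ref{lem:and} if there is an AND gate within distance $10L$, and Lemma~\ref{lem:xor} if there is none. Whether $v$ is a center, and which move it receives, is determined by the equations of the gates within distance $\rho+1$ of $v$.

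A set of gates is \emph{separated} if its pairwise distances exceed $2\rho$. When all out-degrees are at most $L$, a ball of radius $2\rho$ contains at most $\beta$ gates.

\begin{lemma}\label{lem:many}
Suppose a residual circuit has $V$ live gates, all of out-degree at most $L$. Then every maximal separated set of centers has size at least $V/K$.
\end{lemma}

\begin{proof}
Let $z$ be the number of gates satisfying (i), and let $z_1$ be the number of proper gates of out-degree one. All remaining gates are regular. Counting wires by their heads and by their tails,
\[
2(V-z)\le Lz+z_1+2(V-z-z_1),
\]
so $z_1\le Lz$. Let $y\ge z$ be the number of centers. Every other gate is within distance $\rho$ of a gate that is not regular. Hence $V\le y+\beta(L+1)z\le(L+2)\beta y$. A maximal separated set of centers has size at least $y/\beta\ge V/K$.
\end{proof}

\section{Circuit Depth Reductions}\label{sec:reductions}

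\subsection{General Boolean Circuits}

We prove the following statement, which allows any number of outputs.

\begin{theorem}\label{thm:cover}
For every $\eps>0$ there is a $k$ such that every circuit $\C$ of size $s$ has a $(2^{\mu(\C)/5+\eps s},k)$-cover.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:cover}]
Delete the gates that have no path to the output. The case $s=0$ is trivial. Otherwise the gate graph is connected, and~\eqref{eq:mu} holds. Take the cover given by Theorem~\ref{thm:cover} for $\eps/2$, and let $k'\ge1$ be its locality. For each tuple, form the conjunction of the conditions
\[
\hat g(x)=\mathrm{op}(\hat a(x),\hat b(x))\quad\text{for every gate $g=\mathrm{op}(a,b)$ of $\C$},\qquad \hat g_{\mathrm{out}}(x)=1,
\]
where $g_{\mathrm{out}}$ is the output gate and $\hat a=a$ for an input variable $a$. Each condition depends on at most $3k'$ variables, so the conjunction is a $3k'$-CNF. If it accepts $x$, then induction along the topological order gives $\hat g(x)=g(x)$ for all $g$, and so $f(x)=1$. Conversely, if $f(x)=1$, then a tuple that is correct on $x$ gives a CNF that accepts $x$. This proves the second bound.

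The function $f$ is also an OR of at most $2^n$ conjunctions of $n\le s+1$ literals, and
\begin{equation}\label{eq:six}
\min\{n,(s-n+1)/5\}\le(s+1)/6 .
\end{equation}
This proves the first bound for $s\ge1/\eps$. For $s<1/\eps$, the function $f$ is a single CNF of width at most $1/\eps+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Write $\mu=\mu(\C)$. We construct a $(2^{\mu/5+O(s/L)},k)$-cover, where the constant in $O(\cdot)$ is absolute and $k$ depends only on $L$. Taking $L$ large then proves the theorem. Below, \emph{bounded} means bounded by a function of $L$. Set
\[
R=KL,\qquad J=3R+1,\qquad B=JL^2 .
\]
If $s<B$, every gate depends on a bounded number of variables, and one tuple suffices. So assume that $s\ge B$.

\paragraph{The procedure.}
Given $x$, substitute it into $\C$ and perform the following steps. To query and retire a gate means to substitute the answer for it.
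\begin{description}
\item[Preparation.] Query and retire the \emph{heavy} gates, that is, those of out-degree more than $L$ in $\C$.
\item[Phase 1.] Repeat $R$ times:
\begin{enumerate}
\item[(a)] query and retire all gates whose current out-degree exceeds $L$;
\item[(b)] select a maximal separated set of gates that have a constant operand, and retire each by the substitution that its equation gives.
\end{enumerate}
\item[Phase 2.] Repeat $R$ times:
\begin{enumerate}
\item[(a)] query and retire all gates whose current out-degree exceeds $L$;
\item[(b)] select a maximal separated set of centers, and perform their moves.
\end{enumerate}
\item[Phase 3.] Query and retire all remaining gates.
\end{description}
The selection method is specified in the proof of Claim~\ref{cl:local}. An outcome $\omega$ of a move in Phase~2(b) has \emph{cost} $\gamma(\omega)/c$. Every other query has two outcomes, each of cost $1$. Thus the outcomes of any query satisfy $\sum2^{-\mathrm{cost}}\le1$.

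In the \emph{true run} on $x$, all queries are answered by the values $g(x)$. By the definition of a move, these values satisfy all equations and rules throughout the true run.

\begin{claim}\label{cl:cost}
Every run has total cost at most a number $\Lambda=\mu/5+O(s/L)$ that is independent of $x$.
\end{claim}

\begin{proof}
Each query in the preparation or in a step (a) destroys the more than $L$ wires leaving the queried gate. There are at most $2s$ wires initially, and their number never grows. So these queries cost at most $2s/L$ in total.

Consider a step (b) of Phase~1. If more than $s/L$ gates have a constant operand, the step retires more than $s/(L\beta)\ge s/R$ gates. This cannot happen $R$ times. So at some moment of Phase~1, at most $s/L$ gates have a constant operand. If there are $V$ live gates and $E$ wires at that moment, then $E\ge2V-2s/L$. Up to that moment, every operation has deleted a vertex of the gate graph or contracted the only wire entering a gate. Hence $E-V\le\mu$, and so $V\le\mu+2s/L$.

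The gains in Phase~2 therefore sum to at most $\mu+2s/L$, and its moves cost at most $(\mu+2s/L)/c$. By Lemma~\ref{lem:many}, a step (b) of Phase~2 that starts with more than $s/L$ live gates retires more than $s/R$ gates. This cannot happen $R$ times either, so Phase~3 costs at most $s/L$. We may take
\[
\Lambda=\frac{\mu+2s/L}{5-1/L}+\frac{3s}{L}=\frac\mu5+O(s/L).\qedhere
\]
\end{proof}

\paragraph{The advice.}
Which gates are queried depends on $x$, so a single list of all answers could not be read locally. We encode the answers block by block. Split the gates into $\lceil s/B\rceil$ fixed blocks of at most $B$ gates. After the preparation, $J$ steps make queries. Each query is \emph{owned} by a gate, namely the center of the move or the single gate queried.

For one step and one block, list all tuples of outcomes of the queries owned by gates of the block. Order the list by nondecreasing total cost, breaking ties lexicographically. If the block owns no query, the list consists of the empty tuple. The tuples satisfy $\sum2^{-\mathrm{cost}}\le1$, so the tuple in position $j$ has cost at least $\log j$.

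An \emph{advice string} consists of values for the at most $2s/L$ heavy gates, together with $m=J\lceil s/B\rceil$ positive integers $j_1,\dots,j_m$ whose product is at most $2^\Lambda$. There is one integer for each step and block. By Claim~\ref{cl:cost}, the true run on any $x$ yields an advice string, in which the integers are the positions of the true tuples. The number of advice strings is at most
\[
2^{2s/L}\sum_{j_1,\dots,j_m\ge1}\left(\frac{2^\Lambda}{j_1\cdots j_m}\right)^{1+1/L}
\le2^{2s/L}\,2^{(1+1/L)\Lambda}\,(1+L)^m=2^{\mu/5+O(s/L)} .
\]
Here we used $\sum_{j\ge1}j^{-1-1/L}\le1+L\le2^L$ and $m\le2s/L^2$.

\paragraph{The decoder.}
Fix an advice string. On an arbitrary input $x$, run the procedure and take the outcomes from the advice. If a position exceeds the length of its list, use the first tuple. The outcomes may be false, but all operations are still defined.

At the end, every gate has a rule that refers only to gates retired after it. Evaluating the rules in reverse order of retirement defines a value $\hat g(x)$ for every gate $g$. If the advice comes from the true run on $x$, then the decoder reproduces that run, and $\hat g(x)=g(x)$ for all $g$. The next claim therefore completes the proof.
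\end{proof}

\begin{claim}\label{cl:local}
The separated sets can be selected so that, for every fixed advice string, every function $\hat g$ depends on a bounded number of variables.
\end{claim}

\begin{proof}
Let $\Gamma$ be the graph on the gates in which two gates are adjacent if they lie in the same block, or if neither is heavy and a wire of $\C$ joins them. This graph does not depend on $x$, and its degrees are at most $L+2+B$. Call a quantity attached to a gate $g$ \emph{$r$-local} if, as a function of $x$, it depends only on the variables that feed gates within $\Gamma$-distance $r$ of $g$. Call it \emph{local} if this holds for a bounded $r$. A local quantity depends on a bounded number of variables.

The \emph{state} of a gate records whether it is live, together with its equation or its rule. We show by induction that after each step there is a bounded $r$, independent of $x$ and of the advice, such that:
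\begin{itemize}
\item every state is $r$-local;
\item the state of $g$ mentions only gates within $\Gamma$-distance $r$ of $g$.
\end{itemize}
After the preparation this holds with $r=1$, since the values of the heavy gates are part of the advice. Assume that it holds before some step.

The gates within residual distance $t$ of $g$ lie within $\Gamma$-distance $tr$ of $g$. They can be found, together with their equations and out-degrees, from the states within $\Gamma$-distance $(t+1)r$. So the following are all local: whether $\out(g)>L$, whether $g$ has a constant operand, whether $g$ is a center, and the move at $g$.

To select a separated set, fix a coloring of the gates in which distinct gates within $\Gamma$-distance $2\rho r$ receive different colors. A bounded number of colors suffices, and the coloring is independent of $x$ and of the advice. Process the colors in order. Select each eligible gate of the current color unless a previously selected gate lies within residual distance $2\rho$ of it. Gates of the same color are more than $2\rho$ apart in the residual circuit, so the result is a maximal separated set. Each color increases the locality radius by a bounded amount. Hence being selected is local.

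The outcome of a query is determined by the advice and by the queries owned by the gates of the same block. These gates form a clique in $\Gamma$, so the outcome is local. In a step (b), the new state of a gate is determined by its old state and by the selected gate within distance $\rho$, if there is one, together with that gate's move and outcome. In the other steps, it is determined by its old state and by the answers for the gate and its operands. So the new states are local. They mention only gates within $\Gamma$-distance $2\rho r$. There are $4R+1$ steps after the preparation, so the radius stays bounded, and the induction is complete.

Finally, consider a chain of gates in which each occurs in the rule of the previous one. The gates of the chain that were retired in one step belong to a single move or query, so there are at most $\beta$ of them. The chain thus has length at most $(4R+2)\beta$. Hence $\hat g(x)$ is determined by the final states within bounded $\Gamma$-distance of $g$, and it is local.
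\end{proof}

\subsection{Linear Circuits}

For rigidity we need the advice and the decoder to be linear. We check that the procedure provides this when all gates are XORs.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Consider the true run on a linear circuit with $s$ gates and cycle rank $\mu$. Every equation and every rule says that a gate is a sum of at most two gates and a \emph{constant term}. Call a residual circuit without its constant terms its \emph{shape}. The only moves used are free moves, Cases~1 and~2 of Lemma~\ref{lem:three}, and Lemma~\ref{lem:xor}. In each of them, the queried set and the new shape depend only on the old shape. The same is true of the selections and of the other steps. So the sequence of shapes is the same for all $x$.

In a move from Lemma~\ref{lem:xor}, query only $r$ gates of $T$ whose values parametrize $\Omega$. These gates can be chosen from the shape alone. Their values and the equations of $N$ form $|N|+r$ independent equations, and each recorded rule is a fixed linear combination of these. Now every move with gain $\gamma$ queries at most $\gamma/c$ gates. By Claim~\ref{cl:cost}, the run queries a fixed list $y_1,\dots,y_t$ of gates with $t\le\mu/5+O(s/L)$.

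Initially, each constant term is a sum of at most two input variables. In each step, every new constant term is a fixed sum of boundedly many old constant terms and queried values. The number of steps and the lengths of the chains of rules are bounded. Hence every gate satisfies an identity
\[
g(x)=\bigoplus_{i\in I_g}x_i\ \oplus\ \bigoplus_{j\in Y_g}y_j(x)
\]
with $|I_g|$ bounded. Each $y_j(x)$ is a linear form. So a bounded number of changes per row brings the rank of the computed matrix to at most $\mu/5+O(s/L)$.

Apply this separately to each component of the gate graph. Suppose a component has $s'$ gates and is fed by $n'$ variables. By connectivity, $n'\le s'+1$. If $s'<L$, the rows it computes have at most $L$ ones, and we change them to zero. Otherwise, either leave these rows unchanged, with rank at most $n'$, or use the bound above. By~\eqref{eq:mu} and~\eqref{eq:six}, the better choice has rank at most $s'/6+O(s'/L)$. Rows computed without gates have at most one nonzero entry, and we change them to zero. Summing the ranks over the components and taking $L$ large proves the theorem.
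\end{proof}

\section{Applications}

\subsection{Circuits of Linear Size}

Following~\cite{GKW21}, let $\alpha(k)$ be the infimum of all $\alpha$ such that circuits of size $s$ are ORs of $2^{\alpha s}$ $k$-CNFs. The first bound of Theorem~\ref{thm:main} immediately gives the following.

\begin{corollary}
We have $\lim_{k\to\infty}\alpha(k)\le1/6$. For every $c<6$ there are $\delta>0$ and $k$ such that every circuit with $n$ inputs and at most $cn$ gates is an OR of $2^{(1-\delta)n}$ $k$-CNFs.
\end{corollary}

\subsection{Depth-Three Hardness, Dispersers, and Rigidity}

The implications drawn in~\cite{GKW21} also hold with larger constants, provided that their hypotheses hold for every constant $k$.

\begin{corollary}
Let $0<\lambda\le1$. Let $f_n$ depend on all of its $n$ variables, and let $M_n$ be a matrix over $\F_2$ with $n$ columns. In each item, assume the hypothesis for every constant $k$ and all sufficiently large $n$.
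\begin{enumerate}
\item If $f_n$ is not an OR of $2^{\lambda n}$ $k$-CNFs, then it requires $(1+5\lambda)n-o(n)$ gates.
\item The same bound holds if $f_n$ is nonconstant on every set of at least $2^{(1-\lambda)n}$ points that is the common zero set of at most $6n+1$ polynomials of degree at most $k$ over $\F_2$.
\item If $\R_{M_n}(\lfloor\lambda n\rfloor)>k$, then $M_n$ requires linear circuits of size $6\lambda n-o(n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix $\eps>0$, and assume that the size $s$ is at most $6n$, as otherwise there is nothing to prove. In the first item, Theorem~\ref{thm:main} gives $(s-n+1)/5+\eps s\ge\lambda n$. In the second, negate $f_n$ if necessary so that it has at least $2^{n-1}$ ones. Each CNF of Theorem~\ref{thm:main} accepts the common zero set of at most $s+1$ polynomials of degree at most $k$. It therefore accepts fewer than $2^{(1-\lambda)n}$ points, and $(s-n+1)/5+\eps s\ge\lambda n-1$. In the third item, Theorem~\ref{thm:linear} gives $(1/6+\eps)s\ge\lambda n$. Since $\eps$ is arbitrary, the bounds follow.
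\end{proof}

\subsection{Open Problems}

The rate five in our analysis is limited by XOR gates of out-degree two and three. Our moves count only the gates they remove, and they take no credit for making the remaining out-degrees uneven. We have no proof that $1/6$ is optimal.

\begin{openproblem}
Is $\lim_{k\to\infty}\alpha(k)=0$? A positive answer would settle the question of~\cite{GKW21} for all $c$.
\end{openproblem}

\begin{openproblem}
Can Theorem~\ref{thm:main} be proved with $k$ polynomial in $1/\eps$?
\end{openproblem}

\begin{thebibliography}{CGKK26}

\bibitem[BBK+24]{BBK24}
A.~Balliu, S.~Brandt, F.~Kuhn, K.~Nowicki, D.~Olivetti, E.~Rotenberg, and J.~Suomela.
Distributed computation with local advice. arXiv:2405.04519, 2024.

\bibitem[CGKK26]{CGKK26}
N.~Chukhin, A.~Golovnev, A.~Kojevnikov, and A.~S. Kulikov.
The exact circuit complexity of counting modulo~3. arXiv:2612.45030.

\bibitem[FGHK16]{FGHK16}
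M.~G. Find, A.~Golovnev, E.~A. Hirsch, and A.~S. Kulikov.
A better-than-$3n$ lower bound for the circuit complexity of an explicit function. In \emph{FOCS}, 2016.

\bibitem[GG26]{GG26}
A.~Golovnev and M.~Gurumukhani.
Sumset structure in local computation. arXiv:2609.22732, 2026.

\bibitem[GKW21]{GKW21}
A.~Golovnev, A.~S. Kulikov, and R.~R. Williams.
Circuit depth reductions. In \emph{ITCS}, 2021. arXiv:1811.04828.

\bibitem[Lin92]{Lin92}
N.~Linial.
Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 21(1):193--201, 1992.

\bibitem[LY22]{LY22}
J.~Li and T.~Yang.
$3.1n-o(n)$ circuit lower bounds for explicit functions. In \emph{STOC}, 2022.

\bibitem[LZ26]{LZ26}
X.~Li and Y.~Zhong.
Short point lists for CNFs and stronger constant-depth circuit hardness. arXiv:2610.27127, 2026.

\bibitem[Ope26]{Ope26}
OpenAI.
Beyond the square-root exponent for depth-three Boolean circuits. Preprint, 2026.

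\bibitem[PPZ97]{PPZ97}
R.~Paturi, P.~Pudl\'ak, and F.~Zane.
Satisfiability coding lemma. In \emph{FOCS}, 1997.

\bibitem[Sch83]{Sch83}
G.~Schnitger.
On depth-reduction and grates. In \emph{FOCS}, 1983.

\bibitem[Val77]{Val77}
L.~G. Valiant.
Graph-theoretic arguments in low-level complexity. In \emph{MFCS}, 1977.

\end{thebibliography}
\end{document}
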